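\documentclass[letterpaper,11pt]{amsart}

\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\setlist[enumerate,1]{label={(\alph*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{nn}[theorem]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\car}{car}
\DeclareMathOperator{\Aff}{Aff}

\begin{document}
\title{Nearly exponential bounds for homeomorphs and for overlap in $d$-complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A homeomorph of $S$ in a simplicial complex is a subcomplex that is homeomorphic to $S$. Linial asked how many faces force a homeomorph of a given $d$-complex. We prove that $O_S(n^{d+1-\lambda})$ faces of dimension $d$ on $n$ vertices suffice, with $\lambda=(C\log d)^{-4d}$. The previous exponent was $d^{-2d^2}$, and the true one is at most exponentially small in $d$.

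The proof rests on a new way to triangulate polyhedra. It also raises the constant in B\'ar\'any's first selection lemma and in Gromov's topological overlap theorem from $d^{-(1+o(1))d}$ to $(C\log d)^{-4d}$. Here the known upper bound is $e^{-(1+o(1))d}$.
\end{abstract}

\maketitle

\section{Introduction}
By a theorem of Mader \cite{Mader}, a graph of large constant average degree contains a subdivision of any given graph. So the density that forces a circle is also, up to a constant factor, the density that forces every other one-dimensional shape. This paper studies the corresponding density in high dimensions.

\begin{dfn}
Let $S$ and $X$ be finite simplicial complexes. A \emph{homeomorph} of $S$ in $X$ is a subcomplex of $X$ that is homeomorphic to $S$.
\end{dfn}

Luria and Tessler \cite{LT} proved that a spanning homeomorph of the $2$-sphere appears in the random $2$-complex at density $\sqrt{27e/(256n)}$, and asked which conditions guarantee one in a general complex. Density alone cannot force a spanning subcomplex. Once that requirement is dropped, however, the exponent in their theorem is also the right one in the worst case: Brown, Erd\H{o}s and S\'os \cite{BES} showed that the density needed to force a $2$-sphere is of order $n^{-1/2}$. The same holds for all closed surfaces \cite{KPTZ,Sankar}.

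Linial asked what happens for arbitrary topological types (see \cite{KLNS,LNY}). Let $\lambda_d$ be the supremum of those $\lambda$ such that, for every $d$-complex $S$, an $n$-vertex complex with no homeomorph of $S$ has $O_S(n^{d+1-\lambda})$ faces of dimension $d$. It is not obvious that $\lambda_d>0$. This was shown by Keevash, Long, Narayanan and Scott \cite{KLNS} for $d=2$, and in general by Long, Narayanan and Yap \cite{LNY}, whose bound is $\lambda_d\geq d^{-2d^2}$. Newman and Pavelka \cite{NP} conjectured that $\lambda_d\geq (d+1)/(2^{d+1}-2)$. They proved the reverse inequality under the assumption that the number of triangulated $d$-spheres is exponential in the number of facets.

We determine $\log(1/\lambda_d)$ up to a factor of $O(\log\log d)$. Throughout the paper
\[
w_d=(C\log d)^{4d},
\]
where $C$ is a sufficiently large absolute constant.

\begin{theorem}\label{thm:main}
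Let $d\geq 3$.
\begin{enumerate}
\item\label{it:first} There are $n$-vertex complexes with $\Omega\big(n^{d+1-d2^{1-d/2}}\big)$ faces of dimension $d$ and no homeomorph of the $d$-sphere.
\item\label{it:second} For every $d$-complex $S$ there is a constant $C_S$ such that every $n$-vertex complex with at least $C_Sn^{d+1-1/w_d}$ faces of dimension $d$ contains a homeomorph of $S$.
\end{enumerate}
In particular, $(C\log d)^{-4d}\leq\lambda_d\leq d2^{1-d/2}$.
\end{theorem}

Item \ref{it:first} is a short deletion argument, included only to calibrate Item \ref{it:second}.

The same method applies to an older problem. The first selection lemma, due to Boros and F\"uredi \cite{BF} in the plane and to B\'ar\'any \cite{Barany} in general, says that for any $n$ points in $\R^d$, some point lies in a $(c_d-o(1))$-fraction of the $d$-simplices that they span. B\'ar\'any obtained $c_d\geq(d+1)^{-d}$. Gromov \cite{Gromov} obtained $c_d\geq \frac{2d}{(d+1)(d+1)!}$, even when the simplices are allowed to bend. His proof was simplified in \cite{Karasev} and refined in \cite{MW,KMS}. To our knowledge, all the lower bounds so far have the form $d^{-(1+o(1))d}$, whereas the upper bound of Bukh, Matou\v{s}ek and Nivasch \cite{BMN} is $(d+1)!/(d+1)^{d+1}=e^{-(1+o(1))d}$. We close most of this gap.

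\begin{theorem}\label{thm:overlap}
Let $d\geq 2$, and let $f$ be a continuous map from the $d$-skeleton of the simplex on $n$ vertices to $\R^d$. Then some point of $\R^d$ lies in the images of at least
\[
\left((C\log d)^{-4d}-o(1)\right)\binom{n}{d+1}
\]
faces of dimension $d$, where $o(1)\to0$ as $n\to\infty$, uniformly in $f$.
\end{theorem}

Both theorems come from one statement about triangulations.

\begin{dfn}
A \emph{coloring} of a complex of dimension at most $d$ assigns to each vertex a color in $\{0,\ldots,d\}$, so that adjacent vertices have different colors. A path in the $1$-skeleton is \emph{descending} if the colors decrease along it. The \emph{weight} $w(v)$ of a vertex is the number of descending paths that start at $v$, including the trivial one. The weight of the colored complex is $\max_v w(v)$.
\end{dfn}

\begin{theorem}\label{thm:light}
Let $d\geq2$. Every finite $d$-complex has a subdivision with a coloring of weight at most $w_d$.
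\end{theorem}

The simplices of this subdivision are curved (see Section \ref{sec:cells}). We do not know whether weight $C^d$ can be achieved. That would remove the logarithms from both theorems. We have not optimized the constants, and our bounds are of interest only for large $d$.

\subsection{An outline of the paper and the proof}
\subsubsection{The ideas}
In both applications we map a triangulation into a host, one color after the other. The loss incurred at a vertex is the sum of the losses at its earlier neighbors, so the total loss is governed by the weight. The barycentric subdivision, which is the triangulation used in \cite{LNY}, has weight at least $(d+1)!$. The same factorial appears in Gromov's bound.

To do better, we handle the colors in blocks of length $k$. Suppose that we can cut our complex into cells, without changing its $(k-1)$-skeleton, so that each closed cell contains at most $M$ faces of this skeleton. In the barycentric subdivision of these cells, the first $k$ colors cost a factor of about $Mk^k$. The remaining colors span a complex of dimension $d-k$, and we repeat the process there. The resulting weight is about $(Mk^k)^{d/k}$. If we do not cut at all, then $M\geq\binom{d+1}{k}$ and nothing is gained.

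We cut as follows. Place the $d+1$ vertices of a simplex at points of $\R^k$. A point of the simplex with barycentric coordinates $(x_i)$ defines heights $-\log x_i$ over these points, and generic heights define a triangulation in $\R^k$. We group the points of the simplex according to this triangulation. For example, if $k=2$ and the vertices $0,1,2,3$ of a tetrahedron are placed around a square, then the tetrahedron is cut along the surface $x_0x_2=x_1x_3$, and each half contains only five of the six edges. In general, the low-dimensional faces in a closed cell all belong to one triangulation.

It remains to find $d+1$ points in general position in $\R^k$ all of whose triangulations are small. For $k$ of order $\log^2d$, random points give $M=(O(k))^k$. The weight is then $(O(k^2))^d$, as required.

\subsubsection{The order of the proof}
Section \ref{sec:cells} describes the curved cells, and Section \ref{sec:points} constructs the point set. Section \ref{sec:proof} opens with the proof of Theorem \ref{thm:main}\ref{it:first}. We prove Theorem \ref{thm:light} in Subsections \ref{step1} and \ref{step2}, and deduce Theorem \ref{thm:main}\ref{it:second} and Theorem \ref{thm:overlap} from it in Subsections \ref{step3} and \ref{step4}. Two technical claims are proven in the appendix.

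\section{Curved Cells}\label{sec:cells}
All complexes are finite. A \emph{subdivision} of a simplicial complex $K$ is a simplicial complex $K'$, together with a homeomorphism $|K'|\to|K|$ under which every face of $K$ is the image of a subcomplex. We identify $|K'|$ with $|K|$. Every face $\gamma$ of $K'$ lies in a unique minimal face of $K$, its \emph{carrier} $\car(\gamma)$. A subdivision of a subdivision is a subdivision, and a subdivision of a pure $d$-complex is a pure $d$-complex.

A \emph{regular cell complex} is a partition of a compact Hausdorff space into finitely many cells, such that the closure of each cell is a union of cells, and is a closed ball whose interior is that cell. Its \emph{barycentric subdivision} has a vertex for each cell, and a face for each chain of cells under inclusion of closures. It is a standard fact that the barycentric subdivision triangulates the space, with every closed cell as a subcomplex (see \cite{Bjorner}). We color its vertices by the dimensions of the cells.

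\begin{nn}
For a finite set $\sigma$, let $\Delta^\sigma$ be the simplex of probability vectors in $\R^\sigma$. Define
\[
\mu:\R^\sigma\to\Delta^\sigma,\qquad \mu(h)_i=\frac{e^{-h_i}}{\sum_{j\in\sigma}e^{-h_j}}.
\]
This map identifies $\R^\sigma$, modulo the constant vectors, with the interior of $\Delta^\sigma$. By a \emph{cone} we mean a closed rational polyhedral cone $Q\subseteq\R^\sigma$ that contains all the constant vectors. We write $Q^\circ$ for its relative interior, $Q|_\tau$ for its projection to $\R^\tau$ when $\tau\subseteq\sigma$, and $E(Q)$ for the closure of $\mu(Q)$ in $\Delta^\sigma$.
\end{nn}

The following standard lemma, whose proof is in the appendix, describes how $E(Q)$ meets the faces of the simplex.

\begin{lem}\label{lem:closure}
Let $Q\subseteq\R^\sigma$ be a cone and let $\emptyset\neq\tau\subseteq\sigma$. If some $g\in Q$ vanishes on $\tau$ and is positive on $\sigma\setminus\tau$, then $E(Q)$ meets the interior of $\Delta^\tau$ exactly in $\mu(Q|_\tau)$. Otherwise $E(Q)$ is disjoint from the interior of $\Delta^\tau$.
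\end{lem}

We also need to know that $E(Q)$ is a ball. For this we use the toric cubes of Engstr\"om, Hersh and Sturmfels \cite{EHS}. An \emph{open toric cube} is the image of $(0,1)^r$ under a map to $\R^n$ whose coordinates are monomials with nonnegative integer exponents. We quote two theorems.

\begin{theorem}[Basu, Gabrielov and Vorobjov \cite{BGV}]\label{thm:BGV}
Let $T^\circ$ be an open toric cube of dimension $m$, with closure $T$. Then the pair $(T,T^\circ)$ is semialgebraically homeomorphic to $([0,1]^m,(0,1)^m)$.
\end{theorem}

\begin{theorem}[Shiota and Yokoi \cite{SY}]\label{thm:SY}
Compact polyhedra that are semialgebraically homeomorphic are piecewise linearly (PL) homeomorphic.
\end{theorem}

\begin{lem}\label{lem:ball}
For every cone $Q$, the set $E(Q)$ is a closed ball of dimension $\dim Q-1$, and its interior is $\mu(Q^\circ)$.
\end{lem}
\begin{proof}
Write $E=E(Q)$ and $E^\circ=\mu(Q^\circ)$. The intersection of $Q$ with the nonnegative orthant is generated by nonnegative integer vectors $g_1,\ldots,g_r$. The combinations $\sum s_jg_j$ with all $s_j>0$ form the relative interior of this intersection, which is $Q^\circ\cap\R^\sigma_{>0}$. The substitution $t_j=e^{-s_j}$ shows that
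\[
T^\circ=\{(e^{-h_i})_{i\in\sigma}:h\in Q^\circ\cap\R^\sigma_{>0}\}
\]
is an open toric cube, of dimension $\dim Q$. Since $Q$ contains the constants, $T^\circ$ and its closure $T$ are given by
\[
T^\circ=\{s\,x/\|x\|_\infty:x\in E^\circ,\ 0<s<1\},\qquad
T=\{s\,x/\|x\|_\infty:x\in E,\ 0\leq s\leq1\}.
\]
In particular $E$ and $E^\circ$ are semialgebraic. Also $E^\circ$ is open in $E$, because it is open in $\mu(Q)$, which is the intersection of $E$ with the interior of $\Delta^\sigma$.

Take a semialgebraic triangulation $(K,L)$ of the pair $(E,E\setminus E^\circ)$, see \cite[Section 9.2]{BCR}. Joining it to the origin $o$ gives a semialgebraic triangulation $(o*K,\ K\cup(o*L))$ of $(T,T\setminus T^\circ)$. By Theorems \ref{thm:BGV} and \ref{thm:SY}, $o*K$ is a PL ball of dimension $\dim Q$, with boundary $K\cup(o*L)$. The link of a boundary vertex in a PL ball is a PL ball of one dimension less, and it is bounded by the link of that vertex in the boundary. Applying this to $o$, we find that $K$ is a ball with boundary $L$.
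\end{proof}

\section{Triangulations of Point Sets}\label{sec:points}
In this section $b\geq2$ is an integer and $k=b^2$. A set in $\R^k$ is in \emph{general position} if each of its subsets of size at most $k+1$ is affinely independent. In a fixed dimension $k$, a triangulation on $n$ points may have order $n^{\lceil k/2\rceil}$ simplices. Brass \cite{Brass} constructed point sets for which this exponent is somewhat smaller. We need a much stronger bound, in a range where $k$ grows with $n$.

For a set $\tau$ of $j+1$ points, let $D(\tau)$ be $j!$ times the $j$-dimensional volume of its convex hull. If the points are listed in any order, then $D(\tau)$ is the product of the distances from each point after the first to the affine hull of the earlier ones.

\begin{dfn}
A set $\sigma$ of $k+1$ points in $\R^k$ is \emph{thick} if $D(\sigma)>2^{-16k}$, and \emph{thin} otherwise. A \emph{ladder} is a sequence $\sigma_0,\ldots,\sigma_b$ of sets of size $k+1$ in which, for every $j\geq1$, exactly $b$ points of $\sigma_j$ lie outside $\sigma_0\cup\cdots\cup\sigma_{j-1}$.
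\end{dfn}

A ladder uses $2k+1$ points. A random point set may span many thin simplices, but they cannot be crowded onto so few points.

\begin{prop}\label{prop:random}
There is a set $P\subset\mathbb{Q}^k$ of $2^b$ points in general position, all of $\ell^1$-norm less than $3k$, such that every ladder in $P$ has a thick member.
\end{prop}
The proof is a first moment computation, which we defer to the appendix.

\begin{lem}\label{lem:small}
Let $P$ be as in Proposition \ref{prop:random}. Any triangulation of a $k$-dimensional convex polytope that has all its vertices in $P$ has at most $(2^{23}k)^k$ simplices of dimension $k$.
\end{lem}
\begin{proof}
The $\ell^1$-ball of radius $3k$ has volume $(6k)^k/k!$, so the triangulation has at most $t=(6k)^k2^{16k}$ thick simplices.

Consider the dual graph, in which two $k$-simplices are adjacent if they share $k$ vertices. It is connected, and its degrees are at most $k+1$. Hence the thin simplices induce at most $(k+1)t$ connected components: each component is either adjacent to a thick simplex or is the whole graph. We claim that a component has at most $8^k$ members.

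Pick any $\sigma_0$ in the component. Suppose that $\sigma_0,\ldots,\sigma_j$ have been picked, and let $A$ be their union. The number of vertices outside $A$ is zero for $\sigma_0$, and changes by at most one along an edge of the dual graph. So if some member of the component has at least $b$ vertices outside $A$, then some member has exactly $b$, and we pick it as $\sigma_{j+1}$. There is no thin ladder, so the process stops with $j<b$. At this point $|A|\leq 2k$, and every member of the component has fewer than $b$ vertices outside $A$. The component therefore has at most $2^{2k}|P|^b=8^k$ members.

The total number of $k$-simplices is at most $(k+2)8^kt\leq(2^{23}k)^k$.
\end{proof}

\section{Proofs of the Theorems}\label{sec:proof}
We first prove Theorem \ref{thm:main}\ref{it:first}. As in \cite{NP}, we use a random $(d+1)$-partite complex, so that only colored spheres have to be excluded. Put $j=\lfloor(d+1)/2\rfloor\geq2$ and $\lambda=j2^{1-j}$. Then $\lambda\leq1$ and $\lambda\leq d2^{1-d/2}$.

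The $h$-vector of a triangulated $d$-sphere is nonnegative and symmetric \cite[Chapter II]{Stanley}, so its face numbers satisfy
\[
f_{d-j}=\sum_i\binom{d+1-i}{j}h_i\geq\frac12\sum_ih_i=\frac{f_d}{2}.
\]
Hence some face with $d+1-j$ vertices lies in $m\leq2\binom{d+1}{j}$ facets. Let $v$ be the number of vertices in its link. In a colored sphere, a face of codimension $i$ lies in at least $2^i$ facets. Indeed, for $i\geq1$ any one of its missing colors can be supplied by two different vertices, and we may use induction. Thus $jm\geq2^{j-1}v$, that is, $\lambda m\geq v$. So every colored $d$-sphere contains a member of a finite list of complexes, each of which has $m$ facets and at most $\lambda m+d+1-j$ vertices for some $m$.

Split $n$ vertices into $d+1$ nearly equal classes, and keep each transversal $d$-simplex independently with probability $n^{-\lambda}$. The expected number of $d$-faces is $\Omega(n^{d+1-\lambda})$, and the expected number of copies of complexes from the list is $O(n^{d+1-j})=O(n^{d-1})$. Deleting a $d$-face from each copy proves Item \ref{it:first}.

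We now turn to Theorem \ref{thm:light}. Fix $d\geq2$, and set
\[
b=\lceil\log_2(d+1)\rceil,\qquad k=b^2,\qquad M=2^{k+1}(2^{23}k)^k.
\]
Let $P$ be the set from Proposition \ref{prop:random}, and let $y_0,\ldots,y_d$ be distinct points of $P$.

\subsection{Step one: Cutting simplices into cells}\label{step1}
The cones in the next proof refine the secondary fan of Gelfand, Kapranov and Zelevinsky \cite{GKZ}. The underlying picture, in which translates of a toric variety degenerate to regular subdivisions, is known (see \cite{PSV}). We use it to build a cell structure on the ambient simplex.

\begin{lem}\label{lem:cut}
Let $K$ be a complex with a coloring by $\{0,\ldots,d\}$. There is a regular cell complex on $|K|$ with the following properties.
\begin{enumerate}
\item\label{cut:a} Every face of $K$ is a union of cells.
\item\label{cut:b} The cells of dimension less than $k$ are exactly the interiors of the faces of $K$ of dimension less than $k$.
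\item\label{cut:c} The closure of each cell contains at most $M$ cells of dimension less than $k$.
\end{enumerate}
\end{lem}
\begin{proof}
Place each vertex of color $i$ at $y_i$. The vertices of a face $\sigma$ then occupy distinct points in general position. Let $\Aff_\sigma\subseteq\R^\sigma$ be the space of restrictions to these points of affine functions on $\R^k$. It contains the constants, and has dimension $\min(k+1,|\sigma|)$.

For each face $\sigma$ we choose a finite set $\mathcal H_\sigma$ of rational hyperplanes in $\R^\sigma$, all containing $\Aff_\sigma$. They divide $\R^\sigma$ into relatively open regions of various dimensions, whose closures we call the cones of $\sigma$. We go from the larger faces to the smaller ones, and put two kinds of hyperplanes in $\mathcal H_\sigma$.
\begin{itemize}
\item For each $\rho\subseteq\sigma$ of size $k+2$, we take the hyperplane $\{h:h|_\rho\in\Aff_\rho\}$.
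\item For each face $\sigma'\supsetneq\sigma$ and each cone $Q$ of $\sigma'$, we write $Q|_\sigma$ as an intersection of finitely many rational half-spaces through the origin, and take their bounding hyperplanes. These contain $\Aff_\sigma$, because $Q|_\sigma$ does.
\end{itemize}
If $|\sigma|\leq k+1$, then $\Aff_\sigma=\R^\sigma$ and $\mathcal H_\sigma$ is empty.

Our cells are the sets $\mu(Q^\circ)\subseteq\Delta^\sigma$, where $\sigma$ is a face of $K$ and $Q$ is a cone of $\sigma$. They partition $|K|$, and \ref{cut:a} holds. By Lemma \ref{lem:closure} and the choice of the hyperplanes of the second kind, the closure $E(Q)$ of a cell is a union of cells. By Lemma \ref{lem:ball} it is a ball, with the cell as its interior. So we have a regular cell complex. The interior of a face of dimension at most $k$ is a single cell, and every cell in the interior of a larger face has dimension at least $\dim\Aff_\sigma-1=k$. This proves \ref{cut:b}.

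Property \ref{cut:c} is clear for cells in faces with at most $k+1$ vertices. Let $|\sigma|\geq k+2$. Each cone of $\sigma$ lies in a full-dimensional one, so it is enough to treat a full-dimensional cone $Q$. Given $h\in Q^\circ$, lift the points of $\sigma$ to the heights $h$. Because of the hyperplanes of the first kind, no $k+2$ lifted points lie on a common hyperplane. Therefore the lower faces of their convex hull project to a triangulation $\mathcal T$ of the convex hull of $\sigma$ in $\R^k$.

A set of $k+1$ points is a simplex of $\mathcal T$ exactly when all the other lifted points lie above the hyperplane through its lift. This depends only on the position of $h$ relative to the hyperplanes of the first kind. So $\mathcal T$ is the same for all $h\in Q^\circ$.

Suppose that $|\tau|\leq k$ and that $E(Q)$ meets the interior of $\Delta^\tau$. By Lemma \ref{lem:closure}, some $g\in Q$ vanishes on $\tau$ and is positive on $\sigma\setminus\tau$. Take $h\in Q^\circ$. Since $\tau$ is affinely independent, we may subtract an element of $\Aff_\sigma$ and assume that $h$ vanishes on $\tau$. For large $t$, the vector $h+tg\in Q^\circ$ vanishes on $\tau$ and is positive elsewhere. Hence $\tau$ is a face of $\mathcal T$. By Lemma \ref{lem:small}, $\mathcal T$ has at most $M$ faces.
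\end{proof}

\subsection{Step two: Iterating over blocks of colors}\label{step2}
We say that a vertex of color $c$ belongs to \emph{block} $\lfloor c/k\rfloor$.

\begin{lem}\label{lem:blocks}
Let $K$ be a complex of dimension at most $r$, where $r\leq d$. Then $K$ has a subdivision $K^*$ with a coloring by $\{0,\ldots,r\}$, in which every vertex $v$ satisfies the following.
\begin{enumerate}
\item\label{bl:a} At most $k^k$ descending paths from $v$ stay in the block of $v$.
\item\label{bl:b} In each earlier block, $v$ has at most $M$ neighbors.
\end{enumerate}
\end{lem}
\begin{proof}
In the barycentric subdivision of a simplicial complex, the descending paths from a face with $j$ vertices correspond to the ordered partitions of a $j$-element set, so there are at most $j^j$ of them. This settles the case $r<k$. We continue by induction on $r$.

Let $r\geq k$. After a barycentric subdivision we may assume that $K$ is colored. Let $K'$ be the barycentric subdivision of the cell complex from Lemma \ref{lem:cut}. By Lemma \ref{lem:cut}\ref{cut:a}, it is a subdivision of $K$. Let $U$ and $Z$ be the subcomplexes of $K'$ induced by the cells of dimension less than $k$ and at least $k$, respectively. Then $K'$ is a subcomplex of the join $U*Z$, and $\dim Z\leq r-k$. By Lemma \ref{lem:cut}\ref{cut:b}, $U$ is the barycentric subdivision of the $(k-1)$-skeleton of $K$. By Lemma \ref{lem:cut}\ref{cut:c}, each vertex of $Z$ has at most $M$ neighbors in $U$.

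Let $Z^*$ be the subdivision of $Z$ given by the induction hypothesis, with all colors increased by $k$. Define
\[
K^*=\{\alpha\cup\gamma:\ \alpha\in U,\ \gamma\in Z^*,\ \alpha\cup\car(\gamma)\in K'\},
\]
where empty faces are allowed. The homeomorphism $|Z^*|\to|Z|$ and the identity of $|U|$ extend to a homeomorphism $|U*Z^*|\to|U*Z|$. The preimage of a face $\alpha\cup\beta$ of $K'$ is the join of $\alpha$ with the part of $Z^*$ that subdivides $\beta$, and $K^*$ is the union of these preimages. So $K^*$ is a subdivision of $K'$, and hence of $K$.

The complexes $U$ and $Z^*$ are induced subcomplexes of $K^*$, and $U$ forms block $0$. This gives \ref{bl:a} for all vertices, and \ref{bl:b} for neighbors outside block $0$. Finally, let $v$ be a vertex of $Z^*$, and fix a vertex $z$ of its carrier in $Z$. Every neighbor of $v$ in $U$ is adjacent to $z$ in $K'$, so there are at most $M$ of them.
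\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:light}]
Apply Lemma \ref{lem:blocks} with $r=d$, and let $W_j$ be the largest weight of a vertex in block $j$. A descending path first runs inside its own block, and then either stops or steps to an earlier block. Thus
\[
W_j\leq k^k\Big(1+M\sum_{i<j}W_i\Big),
\]
and by induction $W_j\leq k^k(1+Mk^k)^j$. Since $j\leq d/k$ and $1+Mk^k\leq(2^{25}k^2)^k$, the weight of $K^*$ is at most $k^k(2^{25}k^2)^d$. As $k=O(\log^2d)$, we have $k^k=2^{O(d)}$, and the weight is at most $(C\log d)^{4d}$ for a suitable absolute constant $C$.
\end{proof}

\subsection{Step three: Embedding complexes of small weight}\label{step3}
For a vertex $v$ of a colored complex, let $N(v)$ be the set of its neighbors of smaller color. Then
\begin{equation}\label{eq:weight}
w(v)=1+\sum_{u\in N(v)}w(u).
\end{equation}
An \emph{initial face ending at $v_j$} is a face $(v_0,\ldots,v_j)$ in which $v_i$ has color $i$ for each $i$. Every $d$-face is an initial face.

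The next lemma is a form of dependent random choice \cite{FS}. As in \cite{LNY}, the colors are embedded one at a time inside the links of randomly chosen vertices.

\begin{lem}\label{lem:embed}
Let $K$ be a pure colored $d$-complex with $m$ vertices and weight at most $w$. Every complex $X$ on the vertex set $[n]$ with at least $2m^3n^{d+1-1/w}$ faces of dimension $d$ contains a copy of $K$.
\end{lem}
\begin{proof}
Let $H\subseteq[n]^{d+1}$ be the set of ordered $d$-faces of $X$. Put $p=|H|/n^{d+1}$ and $q=p/(2m)$. Then $q\leq1$ and $q^wn\geq m^2$.

Choose $a=(a_0,\ldots,a_d)\in H$ uniformly at random. We then choose images $x_v\in[n]$ for the vertices of $K$, one by one, in order of increasing color. When we reach a vertex $v$ of color $j$, we let $\Gamma_v$ be the set of all $y\in[n]$ such that
\[
(x_{v_0},\ldots,x_{v_{j-1}},y,a_{j+1},\ldots,a_d)\in H
\quad\text{for every initial face }(v_0,\ldots,v_{j-1},v),
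\]
and we draw $x_v$ uniformly from $\Gamma_v$. We always have $a_j\in\Gamma_v$. For $j=0$ this holds because $a\in H$, and for $j>0$ because $x_{v_{j-1}}\in\Gamma_{v_{j-1}}$ for each of these faces. So the process is well defined, and it maps every $d$-face of $K$ to a $d$-face of $X$.

Call $v$ \emph{good} if $|\Gamma_v|\geq q^{w(v)}n$, and \emph{bad} otherwise. This is decided before $x_v$ is drawn. Fix a vertex $v$ of color $j$. For any $\alpha\in H$ and $\xi\in[n]^{N(v)}$, successive conditioning gives
\[
\Pr\big(a=\alpha,\text{ and each }u\in N(v)\text{ is good and has }x_u=\xi_u\big)
\leq\frac{1}{pn^{d+1}}\prod_{u\in N(v)}\frac{1}{q^{w(u)}n}.
\]
On this event, $\Gamma_v$ is determined by $\xi$ and $\alpha_{j+1},\ldots,\alpha_d$, and it contains $\alpha_j$. Hence at most $n^{d+|N(v)|}\cdot q^{w(v)}n$ of the pairs $(\alpha,\xi)$ that can occur make $v$ bad. By \eqref{eq:weight},
\[
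\Pr\big(v\text{ is bad and all }u\in N(v)\text{ are good}\big)\leq\frac qp=\frac1{2m}.
\]
Considering a bad vertex of least color, we see that with probability at least $1/2$ all vertices are good.

For any two vertices, the probability that the later one is good and receives the same image as the earlier one is at most $1/(q^wn)\leq m^{-2}$. There are fewer than $m^2/2$ pairs. So with positive probability the map $v\mapsto x_v$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\ref{it:second}]
The complex $S$ is a subcomplex of the $d$-skeleton of a simplex. Let $K$ be the subdivision of this skeleton given by Theorem \ref{thm:light}. It is pure, and one of its subcomplexes is homeomorphic to $S$. Now apply Lemma \ref{lem:embed} with $w=w_d$.
\end{proof}

\subsection{Last step: Finding a heavily covered point}\label{step4}
Here we triangulate the target space, as in \cite{Gromov}. We choose vertices by averaging, in the spirit of \cite{Karasev}, and finish with Brouwer's fixed point theorem.

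\begin{proof}[Proof of Theorem \ref{thm:overlap}]
Each tuple $y\in[n]^{d+1}$ spans a closed face $\langle y\rangle$ of dimension at most $d$. For $z\in\R^d$ put
\[
B_z=\{y\in[n]^{d+1}:z\in f(\langle y\rangle)\},\qquad \beta=\max_z\frac{|B_z|}{n^{d+1}}.
\]
Only $O_d(n^d)$ tuples have a repeated entry, so it suffices to prove that $\beta\geq1/w_d$. Assume that $\beta w_d<1$.

There are finitely many sets $f(\langle y\rangle)$, and they are compact. So every $z$ has an open neighborhood $O_z$ such that $y\in B_z$ whenever $f(\langle y\rangle)$ meets $O_z$. Let $\Omega\subset\R^d$ be a $d$-simplex that contains the image of $f$, and let $\delta$ be a Lebesgue number of the cover of $\Omega$ by the sets $O_z$. Triangulate $\Omega$ by simplices of diameter less than $\delta/2$, and let $K$ be the subdivision of this triangulation given by Theorem \ref{thm:light}. For each vertex $u$ of $K$, the union of the faces that contain $u$ has diameter less than $\delta$. We may therefore fix a point $z(u)$ such that this union lies in $O_{z(u)}$.

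We choose $x_v\in[n]$ for the vertices of $K$ in order of increasing color. For an initial face $\phi=(v_0,\ldots,v_j)$ whose vertices have been treated, let
\[
q(\phi)=\Pr\big((x_{v_0},\ldots,x_{v_j},y_{j+1},\ldots,y_d)\in B_{z(v_0)}\big),
\]
where $y_{j+1},\ldots,y_d$ are independent and uniform in $[n]$. Let $\Psi(v)$ be the sum of $q(\phi)$ over the initial faces that end at $v$. When we reach $v$, we choose $x_v$ to minimize $\Psi(v)$.

If $v$ has color $0$, then the average of $\Psi(v)$ over all choices of $x_v$ is at most $\beta$. If $v$ has color $j>0$, then the average of $q(v_0,\ldots,v_{j-1},v)$ is $q(v_0,\ldots,v_{j-1})$, and so the average of $\Psi(v)$ is at most $\sum_{u\in N(v)}\Psi(u)$. By \eqref{eq:weight} and induction,
\[
\Psi(v)\leq\beta w(v)<1\quad\text{for every vertex }v.
\]
For a $d$-face $\phi$ the number $q(\phi)$ is either $0$ or $1$. Hence $q(\phi)=0$ for every $d$-face.

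The assignment $v\mapsto x_v$ extends to a simplicial map $g$ from $|K|=\Omega$ to the domain of $f$. The map $f\circ g:\Omega\to\Omega$ has a fixed point $s$, which lies in some $d$-face $\phi=(v_0,\ldots,v_d)$ of $K$. Then $s\in O_{z(v_0)}$, and $s=f(g(s))$ lies in $f(\langle x_{v_0},\ldots,x_{v_d}\rangle)$. Thus $(x_{v_0},\ldots,x_{v_d})\in B_{z(v_0)}$ and $q(\phi)=1$, a contradiction.
\end{proof}

\appendix
\section{The Deferred Proofs}

\begin{proof}[Proof of Lemma \ref{lem:closure}]
If $g$ exists, then for every $h\in Q$ the points $\mu(h+tg)$ tend to $\mu(h|_\tau)$ as $t\to\infty$. So $\mu(Q|_\tau)\subseteq E(Q)$.

Conversely, suppose that $h^s\in Q$ and that $\mu(h^s)$ tends to a point $x$ in the interior of $\Delta^\tau$ as $s\to\infty$. After adding constants, we may assume that $h^s_i=-\log\mu(h^s)_i$. Then $h^s_i\to-\log x_i$ for $i\in\tau$, and $h^s_i\to\infty$ for $i\notin\tau$. The projection $Q|_\tau$ is polyhedral and hence closed, so $x\in\mu(Q|_\tau)$.

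For a suitable $R$, all the $h^s$ lie in the polyhedron $\{h\in Q:|h_i|\leq R\text{ for all }i\in\tau\}$. This polyhedron is the Minkowski sum of a bounded set and its recession cone $\{g\in Q:g|_\tau=0\}$. So $h^s$ is within a bounded distance of some $g^s\in Q$ that vanishes on $\tau$. For large $s$, this vector is positive on $\sigma\setminus\tau$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:random}]
Take $n=2^b$ independent standard Gaussian points in $\R^k$. They are almost surely in general position.

Let $\ell$ be the distance from such a point to a fixed affine subspace of codimension at least $m\geq1$. The event $\ell\leq t$ confines $m$ independent standard Gaussian coordinates to intervals of length $2t$, so its probability is at most $(2t/\sqrt{2\pi})^m\leq t^m$. Consequently
\begin{equation}\label{eq:moment}
\E\,\ell^{-m/2}\leq1+\int_1^\infty s^{-2}\,ds=2.
\end{equation}
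We show that each of the following three events has probability at most $2^{-k}$.

\emph{Some point has $\ell^1$-norm at least $3k$.} A standard Gaussian $g$ satisfies $\E e^{|g|}\leq2e^{1/2}$. By Markov's inequality the probability is at most $n(2e^{-5/2})^k\leq(4e^{-5/2})^k\leq2^{-k}$.

\emph{Some set $\tau$ of $k+1-b$ points has $D(\tau)\leq2^{-4k}$.} For a fixed $\tau$, the number $D(\tau)$ is a product of $k-b$ distances. Each is the distance from a new point to an affine subspace of codimension at least $b$ that is spanned by earlier points. By \eqref{eq:moment} and successive conditioning, $\E D(\tau)^{-b/2}\leq2^k$. There are at most $n^k=2^{bk}$ sets, so the probability is at most $2^{bk}\cdot2^k\cdot2^{-2bk}\leq2^{-k}$.

\emph{Some ladder has $D(\sigma_j)/D(\tau_j)\leq2^{-12k}$ for all $1\leq j\leq b$, where $\tau_j=\sigma_j\cap(\sigma_0\cup\cdots\cup\sigma_{j-1})$.} Fix a ladder, and expose its points in the order of their first appearance. The product of the $b$ ratios is a product of $b^2=k$ distances, one for each point outside $\sigma_0$. Each is the distance from that point to a proper affine subspace spanned by earlier points. By \eqref{eq:moment} with $m=1$,
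\[
\E\prod_{j=1}^b\left(\frac{D(\sigma_j)}{D(\tau_j)}\right)^{-1/2}\leq2^k.
\]
So a fixed ladder has the stated property with probability at most $2^{k-6bk}$. A ladder is determined by an ordered list of its $2k+1$ points and the $b$ subsets $\tau_j$ of this list. Hence there are at most $n^{2k+1}2^{(2k+1)b}\leq2^{5bk}$ ladders, and the probability is at most $2^{k-bk}\leq2^{-k}$.

Since $k\geq4$, with positive probability none of the three events occurs. In that case every ladder has an index $j$ with $D(\sigma_j)>2^{-12k}D(\tau_j)>2^{-16k}$, because $|\tau_j|=k+1-b$. All the required properties are open conditions on the points, so a small perturbation makes the points rational.
\end{proof}

\end{document}
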